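\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\uloc}{\mathrm{ul}}

\title{Global solutions to the compressible Euler equations with heat conduction and the validity of Dyson's isothermal hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Global classical solutions without symmetry are constructed for the three-dimensional Euler--Fourier system, describing an isolated, inviscid, heat-conducting gas of finite mass and energy. Every linearly expanding Gaussian solution of Dyson is nonlinearly stable for conductivities $\kappa T^b$, with $b$ in an explicit interval containing $0$. For constant conductivity we also prove a theorem of Grassin--Serre type: if the velocity is expansive and the gas is sufficiently cold, the density and temperature profiles may be arbitrary on any bounded set. When $b\le 2\alpha/3$, where $\alpha$ is the heat capacity, all these flows become isothermal uniformly in space, as Dyson postulated. This threshold is sharp. Conduction destroys finite propagation and produces algebraic tails in the region where the Gaussian density amplifies sound waves. We handle this by splitting the solution into an analytic part carrying the tails and an exponentially decaying Sobolev part.
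\end{abstract}

\section{Introduction}

An inviscid ideal gas in $\R^3$ that conducts heat according to Fourier's law obeys the Euler--Fourier system
\begin{align}
\partial_t\rho+\dv(\rho u)&=0,\label{mass}\\
\rho(\partial_tu+u\cdot\nabla u)+\nabla(\rho T)&=0,\\
\alpha\rho(\partial_tT+u\cdot\nabla T)+\rho T\dv u&=\kappa\dv(T^b\nabla T).\label{heat}
\end{align}
Here $\rho>0$ is the density, $u$ the velocity and $T>0$ the temperature. The constant $\alpha>0$ is the heat capacity, so the adiabatic exponent is $\gamma=1+1/\alpha$. We take $\kappa>0$ and $b\ge0$. The standard choice is $b=0$. For a monatomic gas, $\alpha=3/2$, kinetic theory gives $b=1/2$ for hard spheres and $b=1$ for Maxwell molecules. Our gas has finite mass and is isolated, meaning that no heat passes through infinity:
\begin{equation}\label{flux}
\int_{\R^3}\dv(T^b\nabla T)\,dx=0.
\end{equation}
This condition makes the total energy $\int\rho(\frac12|u|^2+\alpha T)\,dx$ constant.

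Dyson \cite{Dy} modeled a gas cloud by assuming that its temperature depends only on time, and found explicit expanding solutions with Gaussian density. Rickard \cite{Ri} proved that the linearly expanding ones are stable under compactly supported perturbations when $\kappa=0$. In that case $T\rho^{-1/\alpha}$ is constant along trajectories, so particles exchange no heat. The mechanism behind Dyson's hypothesis is present only when $\kappa>0$. This article answers two questions about that case: whether expansion still yields open sets of global smooth solutions, and whether the gas actually becomes isothermal.

\subsection{Existence Theories for the Euler--Fourier System}

In one dimension, conduction prevents shock formation for small perturbations of a constant state \cite{Kaw}. See \cite{GLWX} for the recent stability theory of Riemann solutions, and \cite{DH} for breakdown with large data in the closely related equations of thermoelasticity. In several dimensions conduction does not damp vorticity, and the dissipativity condition of \cite{Kaw} fails. Lu--Zhou \cite{LZ} obtained small global solutions near a constant state in $\R^3$ under radial symmetry, which removes the vorticity. Without symmetry, there are non-unique global weak solutions, due to Chiodaroli--Feireisl--Kreml \cite{CFK}, and local classical solutions, including those of Gu--Wang \cite{GW} with a free boundary.

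For $\kappa=0$, expansion is a well-understood source of global solutions. Serre \cite{Se} and Grassin \cite{Gr} treated expansive velocities with small sound speed. The affine motions of Ovsyannikov \cite{Ov}, Dyson \cite{Dy} and Sideris \cite{Si} provide large examples. Their stability with a physical vacuum boundary was proved by Had\v zi\'c--Jang \cite{HJ}, Shkoller--Sideris \cite{SS} and Rickard--Had\v zi\'c--Jang \cite{RHJ}. Small densities are treated in \cite{PHJ}, and radial viscous isentropic flows in \cite{HXY}. None of these stability results includes conduction. The proof in \cite{Ri}, the work closest to ours, rests on finite propagation of the perturbation, which is lost for every $\kappa>0$.

The temperature of our solutions stays positive at spatial infinity. This agrees with the result of Li--Xin \cite{LX} that conduction forces such behavior in one-dimensional viscous flows with rapidly decaying density.

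\subsection{Isothermal Affine Motion}

Given $\overline T>0$ and a smooth curve $A:[0,\infty)\to\mathrm{GL}^+(3)$, set
\begin{equation}\label{affine}
\rho_A=\frac{e^{-|A^{-1}x|^2/2}}{\det A},\qquad u_A=A'A^{-1}x,\qquad T_A=\overline T(\det A)^{-1/\alpha}.
\end{equation}
These functions solve \eqref{mass}--\eqref{flux}, for all $\kappa$ and $b$, when
\begin{equation}\label{ode}
A''=T_AA^{-\top}.
\end{equation}
We then call them a \emph{Dyson solution}. A constant factor in the density could be absorbed into $\kappa$. The solution is \emph{linearly expanding} if $\det A\gtrsim(1+t)^3$. Throughout,
\[
\beta=\frac3\alpha,\qquad \delta=\min\Big\{1,\frac\beta2\Big\},\qquad O=\frac A{1+t}.
\]
The following facts are essentially contained in \cite{Si}.

\begin{lemma}\label{L:A}
If $\alpha\ge3/2$, every Dyson solution is linearly expanding. For any $\alpha>0$, a linearly expanding Dyson solution satisfies
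\begin{equation}\label{frame}
|O|+|O^{-1}|+(1+t)^{1+\delta}|O'|\lesssim1.
\end{equation}
\end{lemma}

\begin{proof}
The function $I=\frac12|A-tA'|^2+\alpha t^2T_A$ satisfies $I'=(2\alpha-3)tT_A$. If $\alpha\ge3/2$, then $I'\le(2-\beta)I/t$. Hence $T_A\lesssim(1+t)^{-\beta}$, which is the first claim.

Conservation of $\frac12|A'|^2+\alpha T_A$ bounds $O$. Linear expansion then bounds $O^{-1}$. Finally,
$((1+t)^2O')'=(1+t)A''$ is bounded by $C(1+t)^{-\beta}$. Integration gives \eqref{frame}.
\end{proof}

A \emph{frame} is any pair $(A,\overline T)$ satisfying \eqref{frame}. It need not solve \eqref{ode}.

\section{Formulation and Main Global Existence Results}

\subsection{Co-moving Coordinates}

We assume throughout that
\begin{equation}\label{brange}
0\le b\le b^*:=\frac{2+\delta}{\beta}=\frac{2\alpha}3+\min\Big\{\frac\alpha3,\frac12\Big\}.
\end{equation}
As in \cite{Se}, we compactify time. Set $s=\int_0^th$ and $S=\int_0^\infty h<\infty$, where
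\begin{equation}\label{h}
h(t)=\begin{cases}
(1+t)^{-1-\delta},&\beta b<2,\\
(1+t)^{-1}\big(1+\frac\delta2\log(1+t)\big)^{-2},&\beta b=2,\\
(1+t)^{1-\beta b},&\beta b>2.
\end{cases}
\end{equation}
Fix a frame, put $y=A^{-1}x$, and define $\sigma,w,\theta$ as functions of $(s,y)$ by
\begin{equation}\label{unknowns}
\rho=\rho_Ae^\sigma,\qquad u=u_A+hAw,\qquad T=T_A(1+\theta).
\end{equation}
We also write
\[
m=e^{\sigma-|y|^2/2},\quad z=1+\theta,\quad \zeta=\frac{z^{b+1}-1}{b+1},\quad
a=\frac{\dv w}\alpha,\quad D=\partial_s+w\cdot\nabla.
\]
Since $\partial_t+u\cdot\nabla_x=hD$, the system becomes
\begin{align}
D\sigma-y\cdot w+\dv w&=0,\label{S1}\\
Dw+(\mathsf d+B)w+\mu P(z\nabla\sigma+\nabla\theta-\theta y)+\Gamma y&=0,\label{S2}\\
m(Dz+az)&=kL\zeta,\qquad L=\dv(\Lambda\nabla).\label{S3}
\end{align}
Equation \eqref{S1} is equivalent to $\partial_sm+\dv(mw)=0$, and \eqref{flux} to $\int L\zeta\,dy=0$. The coefficients depend only on time:
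\begin{gather*}
\mathsf d=\frac1h\Big(\frac2{1+t}+\frac{h'}h\Big),\qquad
\mu=\frac{\overline T}{(1+t)^{2+\beta}h^2},\qquad
k=\frac{\kappa\overline T^{\,b}(1+t)^{1-\beta b}}h,\\
P=(\det O)^{-1/\alpha}O^{-1}O^{-\top},\qquad
\Lambda=\alpha^{-1}(\det O)^{1-b/\alpha}O^{-1}O^{-\top},\\
B=2O^{-1}\partial_sO,\qquad \Gamma=h^{-2}A^{-1}A''-\mu P.
\end{gather*}
For a Dyson solution $\Gamma=0$. Appendix \ref{A:time} shows that, for some $M\ge1$,
\begin{equation}\label{H}
\begin{gathered}
S\le M,\qquad M^{-1}\le P,\Lambda\le M,\qquad |P_s|+|\Lambda_s|+|B|\le M,\qquad\mathsf d\ge0,\\
0<\mu\le M,\quad\mu_s\le0,\qquad k\ge M^{-1},\quad k(0)\le M,\quad k_s\le Mk^{2-1/M}.
\end{gathered}
\end{equation}
The coefficients are smooth on $[0,S)$, but $\mathsf d$ and $k$ may be unbounded and $\mu$ may tend to zero.

\subsection{Notation}

Fix an integer $N\ge4$. Let $\jy=(1+|y|^2)^{1/2}$ and $\varpi=\jy^{-1}$. We write $\|\cdot\|$, $\|\cdot\|_n$ and $\|\cdot\|_\infty$ for the norms of $L^2$, $H^n$ and $L^\infty$, and $|\nabla^jf|^2=\sum_{|\nu|=j}|\partial^\nu f|^2$. The norm of $H^n_{\uloc}$ is the supremum of the $H^n$ norms over unit cubes \cite{Ka}. We use the standard inclusions $H^1_{\uloc}\cdot H^1\subset L^2$ and $H^n_{\uloc}\cdot H^l\subset H^l$ for $n\ge2$, $0\le l\le n$. On a unit cube $q$ we also have
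\begin{equation}\label{comm}
\|[\partial^\nu,f]g\|_{L^2(q)}\lesssim\|\nabla f\|_{H^{N-1}(q)}\|g\|_{H^{N-1}(q)},\qquad|\nu|\le N.
\end{equation}

A \emph{regular solution} is a classical solution of \eqref{mass}--\eqref{heat} satisfying \eqref{flux} for almost every $t$, such that on each bounded time interval
\begin{gather*}
0<\rho\le Ce^{-c|x|^2},\qquad |u|+|\nabla\log\rho|\le C\langle x\rangle,\qquad|\partial_tT|\le g(t)\langle x\rangle,\\
|\nabla u|+T+T^{-1}+|\nabla T|+\|\nabla T\|\le C
\end{gather*}
for some $c,C>0$ and $g\in L^2_t$. Regular solutions are determined by their data; see Appendix \ref{A:unique}.

\subsection{High-order Quantities}

Initial perturbations belong to the Hilbert space $\cX$ with norm
\[
\|f\|_{\cX}^2=\sum_{|\nu|\le N}\|e^{|y|^2/4}\partial^\nu f\|^2.
\]
It contains all compactly supported $H^N$ functions. At later times we use
\begin{gather*}
\|w\|_{\cW}=|w(0)|+\|\nabla w\|_\infty+\|\nabla^2w\|_{N-2},\qquad
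\|f\|_{\cZ}=\|f\|_\infty+\|\nabla f\|_{N-2},\\
\|f\|_{n,\lambda}^2=\sum_{|\nu|\le n}\|e^{\lambda\jy}\partial^\nu f\|^2.
\end{gather*}
The temperature is estimated through the heating rate $Q=kL\zeta/m$. For $0\le j\le N-2$ put
\[
\cE_j=\frac1k\int m\varpi^{2j}|\nabla^jQ|^2,\qquad
\cD_j=\int\varpi^{2j}|\nabla^{j+1}Q|^2,\qquad
\cE=\sum_j\cE_j,\qquad\cD=\sum_j\cD_j.
\]

\subsection{Main Theorems}

\begin{theorem}[Stability of Dyson's solutions]\label{T1}
Let $\alpha,\kappa>0$ and $0\le b\le b^*$. For every linearly expanding Dyson solution there are $\varepsilon_0,C>0$ with the following property. Any data of the form \eqref{unknowns} with
$\varepsilon:=\|(\sigma_0,w_0,\theta_0)\|_{\cX}\le\varepsilon_0$
generate a unique regular solution for all $t\ge0$, and
\[
\sup_{t\ge0}\big(\|\jy^{-2}\sigma\|_\infty+\|w\|_{\cW}+\|\theta\|_{\cZ}\big)\le C\varepsilon.
\]
\end{theorem}

For $\gamma\le5/3$ this covers every Dyson solution, including rotating and initially contracting ones. In the next theorem the profiles need not be close to affine ones.

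\begin{theorem}[Large expansive data]\label{T2}
Let $\alpha,\kappa>0$ and $b=0$. Let $\rho_0>0$, $\Theta_0>0$ and $u_0$ be smooth on $\R^3$. Suppose that outside some ball
\[
\rho_0=\frac{e^{-|A_0^{-1}x|^2/2}}{\det A_0},\qquad u_0=A_1A_0^{-1}x,\qquad\Theta_0=1
\]
for constant matrices $A_0\in\mathrm{GL}^+(3)$ and $A_1$. Suppose also that for no $x$ does $\nabla u_0(x)$ have an eigenvalue in $(-\infty,0]$. Then, for all sufficiently small $\varepsilon>0$, the data $(\rho_0,u_0,\varepsilon\Theta_0)$ generate a unique regular solution for all $t\ge0$. So do all data sufficiently close to them in $\cX$, in the variables \eqref{unknowns} with $A=A_0+tA_1$ and $T_A(0)=\varepsilon$.
\end{theorem}

\begin{theorem}[Dyson's hypothesis]\label{T3}
Let $(\rho,u,T)$ be a solution given by Theorem \ref{T1} or \ref{T2}.

\emph{(i)} As $t\to\infty$, the function $(1+t)^3\rho(t,(1+t)\xi)$ converges in $L^1\cap L^\infty$, and $\langle\xi\rangle^{-1}|u(t,(1+t)\xi)-\xi|\to0$ uniformly.

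\emph{(ii)} If $b\le2\alpha/3$, there is a constant $T_\infty>0$ such that $t^{3/\alpha}T(t,x)\to T_\infty$ uniformly on $\R^3$. Moreover,
\[
\frac{\sup_xT(t,x)}{\inf_xT(t,x)}-1\lesssim
\begin{cases}
(1+t)^{-(2+\delta-\beta b)},&b<2\alpha/3,\\
(\log(2+t))^{-2},&b=2\alpha/3.
\end{cases}
\]

\emph{(iii)} The threshold is sharp. Let $2\alpha/3<b\le b^*$ and fix a linearly expanding Dyson solution. For every sufficiently large $t_0$ there is an open set of perturbations at time $t_0$, containing arbitrarily small ones, whose solutions exist for all $t\ge t_0$ and satisfy
$\inf_{t\ge t_0}(\sup_xT/\inf_xT)>1$.
\end{theorem}

As far as we know, these are the first open sets of data without symmetry for which the Euler--Fourier system has global classical solutions in more than one dimension.

\begin{remark}
For a monatomic gas the threshold is $b=1$, and $b^*=3/2$. The relative variation of temperature is at most $Ct^{-3}$ for constant conductivity and $Ct^{-2}$ for hard spheres. The restriction $b\le b^*$ comes from our use of a lower bound for $k$. We do not treat larger $b$, or large data with $b>0$, and our constants are not uniform as $\kappa\to0$.
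\end{remark}

All three theorems follow from one statement. In it, $V$ is a given smooth solution, possibly zero, of the pressureless equation
\begin{equation}\label{V}
\partial_sV+V\cdot\nabla V+(\mathsf d+B)V=0,\qquad\operatorname{supp}V(s)\subset\{|y|\le M\}.
\end{equation}

\begin{proposition}\label{P:main}
Assume \eqref{H}, \eqref{V}, $1+\theta_0\ge1/M$ and
\[
n_0:=\|\sigma_0\|_{\cX}+\|\theta_0\|_{\cX}+\sup_s\|V\|_{N+1}\le M.
\]
There is $\eta_0=\eta_0(N,\alpha,b,M)>0$ such that, if
\[
\eta:=(\sqrt{\mu(0)}+b)\,n_0+\|w_0-V(0)\|_{\cX}+\sup_s|\Gamma|\le\eta_0,
\]
then \eqref{S1}--\eqref{S3} has a classical solution on $[0,S)$ with $\int L\zeta=0$. It satisfies $m\lesssim e^{-c|y|^2}$, $|\nabla\sigma|\lesssim\jy$, $z\gtrsim1$, $\|w-V\|_{\cW}\lesssim\eta$ and
\begin{equation}\label{mainbound}
\sup_s\big(\|\jy^{-2}\sigma\|_\infty+\|\theta\|_{\cZ}+k\osc\theta\big)
+\|\varpi\partial_s\theta\|_{L^2_sL^\infty_y}\lesssim n_0+\eta.
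\end{equation}
The constants depend only on $N,\alpha,b,M$.
\end{proposition}

To see the main difficulty, freeze $y$ in the model system $\sigma_s=y\cdot w-\dv w$, $w_s=-\nabla\sigma$. A wave of frequency $\xi$ has growth exponents $\pm(-|\xi|^2-iy\cdot\xi)^{1/2}$, whose real parts can approach $|y|/2$. This suggests working with exponentially decaying perturbations. However, $\zeta$ is almost harmonic where the density is small, so it approaches its value at infinity only algebraically. These tails act on the velocity through the pressure.

We separate the tails by writing $\zeta=e^L\zeta+(1-e^L)\zeta$. This is the splitting that Ewald \cite{Ew} introduced for Coulomb sums. Gaussian decay of $L\zeta$ makes the first term analytic on the scale $|y|$ and the second exponentially decaying. The flow driven by the first term is found by a Cauchy--Kovalevskaya argument. The rest is controlled with a decreasing exponential weight. No analyticity of the data is needed.

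Section \ref{S:T} estimates and splits the temperature. Sections \ref{S:F} and \ref{S:E} treat the two parts of the flow, and Section \ref{S:P} combines them.

\section{Temperature Estimates}\label{S:T}

In this section \eqref{H} holds, $\|\sigma_0\|_{\cX}\le M$, and $w$ is a \emph{given} continuous vector field with $\|w(s)\|_{\cW}\le M_1$. Constants may also depend on $M_1$. Let $m=e^{-\Phi}$ solve $\partial_sm+\dv(mw)=0$ with $m_0=e^{\sigma_0-|y|^2/2}$, and let $X$ be the flow of $w$.

\begin{lemma}\label{L:m}
There is $c_0>0$ such that
\begin{equation}\label{m1}
m\lesssim e^{-3c_0|y|^2},\qquad\int m\gtrsim1,\qquad
\|\varpi\nabla\Phi\|_{H^{N-2}_{\uloc}}+\|e^{2c_0|y|^2}m\|_{H^{N-1}_{\uloc}}\lesssim1.
\end{equation}
For $1\le|\nu|\le N-2$,
\begin{equation}\label{m2}
|e^{\mp\Phi}\partial^\nu e^{\pm\Phi}|\lesssim\jy^{|\nu|}+\mathbf1_{|\nu|=N-2}|\partial^\nu\Phi|.
\end{equation}
\end{lemma}

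\begin{proof}
The maps $X(s,\cdot)$ are uniformly bi-Lipschitz, $|X(s,0)|\lesssim1$, and $m(s,X)\det\nabla X=m_0$. This proves the first two bounds. Since $D\Phi=\dv w$, the field $G=\varpi\nabla\Phi$ satisfies
\[
DG=-(\nabla w)^\top G-\varpi^2(w\cdot y)G+\varpi\nabla\dv w.
\]
The coefficients and source on the right are bounded in $H^{N-2}_{\uloc}$, and $\nabla w$ is bounded in $W^{N-3,\infty}$. Differentiate up to $N-2$ times and estimate in $L^2$ with the cutoffs $\chi(X^{-1}(s,y)-y_0)$, where $\chi$ is a fixed bump function. These cutoffs are annihilated by $D$ and define a norm equivalent to that of $H^{N-2}_{\uloc}$. Gronwall's inequality bounds $G$ in that space.

In particular $|\nabla^j\Phi|\lesssim\jy$ for $1\le j\le N-3$. The remaining claims follow from the chain rule, because each resulting product has at most one factor of order greater than $N-3$.
\end{proof}

Let $\cV=\{f:\nabla f\in L^2\}$, with norm $\|m_0^{1/2}f\|+\|\nabla f\|$, and write $\bar f=\int mf/\int m$. By the Sobolev inequality and \eqref{m1}, for each $f\in\cV$ there is a constant $f_\infty$ with
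\begin{equation}\label{Poinc}
\|f-f_\infty\|_{L^6}+|f_\infty-\bar f|\lesssim\|\nabla f\|.
\qquad\text{Also}\qquad\|f-\bar f\|_\infty\lesssim\|\nabla f\|_1.
\end{equation}
We replace the conductivity $z^b$ by a given continuous function $\varphi$ and study the linear problem
\begin{align}
D\zeta&=\varphi Q-a(1+(b+1)\zeta),\qquad\zeta(0)=\zeta_0,\label{lin1}\\
\int mQ\psi&=-k\int\Lambda\nabla\zeta\cdot\nabla\psi\qquad(\psi\in\cV).\label{lin2}
\end{align}
When $\varphi=z^b$ this is \eqref{S3}. The choice $\psi=1$ gives the zero flux condition. Estimating $Q$ is in the spirit of the material derivative estimates of Hoff \cite{Ho}.

\begin{proposition}\label{P:T}
There is $\varepsilon_*>0$ such that the following holds if $\sup_s\|\varphi-1\|_{\cZ}\le\varepsilon_*$ and $\zeta_0\in\cX$. Problem \eqref{lin1}--\eqref{lin2} has a unique solution with $\zeta\in L^\infty_{\rm loc}([0,S);\cV)$ and $Q\in L^2_{\rm loc}([0,S);\cV)$. It satisfies
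\begin{gather}
\|\zeta(s)\|_{\cZ}^2+\cE(s)+\int_0^s\cD\lesssim Y(s)^2:=\|\zeta_0\|_{\cX}^2+\int_0^s\|w\|_{\cW}^2,\label{Ta}\\
k\|\nabla\zeta\|_{N-2}\lesssim\|\zeta_0\|_{\cX}+\sup_s\|w\|_{\cW},\label{Tb}\\
\|e^{c_0|y|^2}L\zeta\|\lesssim\cE^{1/2},\qquad
\|e^{c_0|y|^2}L\zeta\|_{N-1}+\|\varpi Q\|_\infty\lesssim\cD^{1/2}.\label{Tc}
\end{gather}
If $b=0$, $\varphi=1$ and $1+\zeta_0\ge1/M$, then $1+\zeta\gtrsim1$.
\end{proposition}

\begin{proof}
\textbf{Existence.} After composition with $X$, the measure $m\,dy$ becomes $m_0\,dy$, and $\Lambda$ becomes the uniformly elliptic matrix $J(\nabla X)^{-1}\Lambda(\nabla X)^{-\top}$, where $J=\det\nabla X$. The time derivative of this matrix is $J(\nabla X)^{-1}(\mathsf M\circ X)(\nabla X)^{-\top}$, with
\[
\mathsf M=\Lambda_s+(\dv w)\Lambda-(\nabla w)\Lambda-\Lambda(\nabla w)^\top.
\]
Differentiating \eqref{lin2}, divided by $k$, in these coordinates gives the weak form on $\cV$ of
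\begin{equation}\label{Qeq}
\begin{gathered}
mD(Q/k)=\dv(\Lambda\nabla Q+F),\\
F=(\mathsf M-(b+1)a\Lambda)\nabla\zeta-(1+(b+1)\zeta)\Lambda\nabla a+\Lambda\nabla((\varphi-1)Q).
\end{gathered}
\end{equation}
Conversely, \eqref{lin1} and \eqref{Qeq} imply \eqref{lin2} if $Q(0)=k(0)L\zeta_0/m_0$. For this initial value $\cE(0)\lesssim\|\zeta_0\|_{\cX}^2$.

Multiplication by $a$ or $\varphi$ is bounded on $\cV$, by \eqref{Poinc}, since these functions are bounded and have gradients in $L^2\cap L^3$. In particular
$\|\nabla((\varphi-1)Q)\|\lesssim\varepsilon_*(\|\nabla Q\|+|\bar Q|)$.
The form acting on $Q$ in \eqref{Qeq} is therefore bounded on $\cV$ and coercive up to a multiple of the $L^2(m_0)$ norm. For given $\zeta$, Lions' theorem for such forms \cite[Chapter 3]{LM} yields a unique $Q\circ X\in L^2\cV\cap CL^2(m_0)$ on compact time intervals. Integrating \eqref{lin1} then defines a new $\zeta$. This map contracts $C\cV$ on short intervals, of a length that is uniform on compact subsets of $[0,S)$. This proves existence and uniqueness.

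We derive the estimates first and justify the differentiations at the end.

\textbf{Elliptic bounds.} By \eqref{lin2}, $\bar Q=0$. Thus \eqref{Poinc} bounds the $L^2$ norm of $Q$ on each unit cube by $C\cD_0^{1/2}$. The decay of $m$ and the embedding $H^2\subset L^\infty$ on unit cubes give
\begin{equation}\label{gap}
k\cE+\|e^{-c_0|y|^2}Q\|_{N-1}^2+\|\varpi Q\|_\infty^2\lesssim\cD.
\end{equation}
Since $L\zeta=mQ/k$, this and \eqref{m1} prove \eqref{Tc}. Taking $\psi=\zeta-\bar\zeta$ in \eqref{lin2} gives $k\|\nabla\zeta\|\lesssim\|m^{1/2}Q\|$. By \eqref{m2}, $\|mQ\|_{N-3}^2\lesssim k\cE$. The operator $L$ has constant coefficients in $y$, so
\begin{equation}\label{ell}
\|\nabla\zeta\|_{N-2}^2\lesssim\cE/k,\qquad\|\zeta\|_{\cZ}^2\lesssim\bar\zeta^2+\cE.
\end{equation}

\textbf{The flux.} We claim that
\begin{equation}\label{Fbound}
\mathcal F:=\sum_{i\le N-2}\|\varpi^i\nabla^iF\|^2\lesssim\|\zeta\|_{\cZ}^2+\|w\|_{\cW}^2+\varepsilon_*^2\cD.
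\end{equation}
The first two terms of $F$ are bounded in $H^{N-2}$ by the product rule. The last produces the terms
$\varpi^i\nabla^l(\varphi-1)\nabla^{i+1-l}Q$, $0\le l\le i+1$.
If $l\le\min\{i,N-3\}$, place $\nabla^l(\varphi-1)$ in $L^\infty$. If $l=i=N-2$, place both $\nabla^l\varphi$ and $\varpi^i\nabla Q$ in $H^1$. If $l=i+1\ge2$, use the bound for $\|\varpi Q\|_\infty$. The case $i=0$ was treated above. This proves \eqref{Fbound}.

\textbf{Energy estimates.} Testing \eqref{Qeq} with $Q$ gives
\[
\partial_s\cE_0+c\cD_0\le\frac{k_s}k\cE_0+C\mathcal F.
\]
Now let $1\le j=|\nu|\le N-2$ and $f=\dv(\Lambda\nabla Q+F)$. Apply $\partial^\nu$ to $D(Q/k)=e^\Phi f$ and use the continuity equation. For $E_\nu=k^{-1}\int m\varpi^{2j}|\partial^\nu Q|^2$ we obtain
\begin{align*}
\partial_sE_\nu-\frac{k_s}kE_\nu
={}&\frac1k\int m\Big((w\cdot\nabla\varpi^{2j})|\partial^\nu Q|^2
-2\varpi^{2j}\partial^\nu Q\,[\partial^\nu,w\cdot\nabla]Q\Big)\\
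&+2\int\varpi^{2j}\partial^\nu Q\,\partial^\nu f+2\int\varpi^{2j}\partial^\nu Q\,\mathcal R_\nu,
\end{align*}
where $\mathcal R_\nu=e^{-\Phi}\partial^\nu(e^\Phi f)-\partial^\nu f$.

The first integral contains only derivatives of $Q$ of orders $1$ to $j$, with coefficients of Gaussian decay. It is bounded by $C\sum_{i<j}\cD_i$. In the second we integrate by parts and use $|\nabla\varpi^{2j}|\lesssim\varpi^{2j-1}$. After summation over $|\nu|=j$ it is at most $-c\cD_j+C\cD_{j-1}+C\mathcal F$. For the third, \eqref{m2} gives
\[
\|\varpi^{j+1}\mathcal R_\nu\|\lesssim\sum_{i<j}\|\varpi^{i+1}\nabla^if\|
+\mathbf1_{j=N-2}\|\varpi\partial^\nu\Phi\|_{H^1_{\uloc}}\|\varpi^2f\|_1
\lesssim\Big(\mathcal F+\sum_{i\le j}\cD_i\Big)^{1/2}.
\]
Here we used $N-2\ge2$. The other factor in the third integral satisfies $\|\varpi^{j-1}\partial^\nu Q\|\le\cD_{j-1}^{1/2}$. Young's inequality yields
\[
\partial_s\cE_j+c\cD_j\le\frac{k_s}k\cE_j+C\sum_{i<j}\cD_i+C\mathcal F.
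\]
Let $E=\sum_j\epsilon^j\cE_j\simeq\cE$, with $\epsilon$ small enough to absorb the lower dissipation terms. Then choose $\varepsilon_*$ small in \eqref{Fbound}. Using \eqref{gap}, we find $c_1>0$ with
\begin{equation}\label{Eineq}
\partial_sE+c_1\cD+2c_1kE\le\frac{k_s}kE+C(E+\bar\zeta^2+\|w\|_{\cW}^2).
\end{equation}
By \eqref{H}, both $k_s/k$ and $2k_s/k$ are at most $c_1k+C$. Averaging \eqref{lin1} gives
\[
|\partial_s\bar\zeta|\lesssim\cD^{1/2}+\|\zeta\|_\infty+\|w\|_{\cW}.
\]
Gronwall's inequality for $E+\bar\zeta^2$, together with \eqref{ell}, proves \eqref{Ta}. If $Y_*$ denotes the right side of \eqref{Tb}, then \eqref{Eineq} and \eqref{Ta} imply
\[
\partial_s(kE)\le k(CY_*^2-c_1kE).
\]
Thus $kE\lesssim Y_*^2$, and \eqref{Tb} follows from \eqref{ell}.

\textbf{Justification.} Mollify $w$ and $\varphi$ in $y$, and approximate $\sigma_0,\zeta_0$ by test functions. Interior parabolic regularity makes the solution smooth in $y$. Inductively in $j$, repeat the calculation with $\varpi$ replaced by $\chi(y/n)\varpi$, where $0\le\chi\le1$ is a cutoff. These weights are at most $\varpi$ and have uniformly bounded gradients. Letting $n\to\infty$ shows that $\cE_j$ and $\int\cD_j$ are finite on compact time intervals. The resulting estimates are uniform in the approximation, and uniqueness identifies the limit.

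\textbf{Positivity.} Let $b=0$, $\varphi=1$, $\ell=M^{-1}e^{-s\sup|a|}$ and $\psi=(\ell-1-\zeta)_+\in\cV$. Then
\[
\frac12\frac d{ds}\int m\psi^2=\int m\psi(\ell_s+a\ell-a\psi)-k\int\Lambda\nabla\psi\cdot\nabla\psi\le C\int m\psi^2.
\]
Since $\psi(0)=0$, we have $\psi=0$.
\end{proof}

The next lemma takes the place of finite propagation. For $R\ge1$ let $\jy_R=(R^2+|y|^2)^{1/2}$. At each fixed time, define $\zeta^\sharp=e^L\zeta$ and $\zeta^\flat=\zeta-\zeta^\sharp$.

\begin{lemma}\label{L:split}
We have $\|\zeta^\sharp\|_\infty\le\|\zeta\|_\infty$. There is $C_*\ge1$, independent of $R$, such that for $n=|\nu|\ge1$ and $\lambda\ge0$,
\[
|\partial^\nu\zeta^\sharp|\le C_RC_*^n\,n!\,\jy_R^{-n-1}\cE^{1/2},\qquad
\|\zeta^\flat\|_{N+1,\lambda}\le C_\lambda\cD^{1/2}.
\]
\end{lemma}

\begin{proof}
The kernel $H_\tau$ of $e^{\tau L}$ is a Gaussian probability density, which gives the first claim. Cauchy's estimate on a polydisc of radius $\sqrt{n\tau}$ gives
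\[
|\partial^\nu H_\tau(y)|\le C^{n+1}n^{n/2}\tau^{-(n+3)/2}e^{-c|y|^2/\tau}.
\]
For $\tau\ge1$, convolve with $L\zeta$ and use \eqref{Tc} and $|y|^2\le2|y-y'|^2+2|y'|^2$. With a smaller $c$,
\[
|\partial^\nu e^{\tau L}L\zeta|\le C^{n+1}n^{n/2}e^{cR^2}\tau^{-(n+3)/2}e^{-c\jy_R^2/\tau}\cE^{1/2}.
\]
Since $\nabla\zeta\in L^2$, we have $\partial^\nu\zeta^\sharp=-\int_1^\infty\partial^\nu e^{\tau L}L\zeta\,d\tau$. Furthermore,
\[
\int_0^\infty\tau^{-(n+3)/2}e^{-c\jy_R^2/\tau}\,d\tau\le C^{n+1}n^{n/2}\jy_R^{-n-1}.
\]
The bound for $\zeta^\sharp$ follows from $n^n\le e^nn!$.

For the other part,
\[
\zeta^\flat=-\int_0^1e^{\tau L}L\zeta\,d\tau,\qquad L\zeta^\flat=(1-e^L)L\zeta.
\]
The operators $e^{\tau L}$, $0\le\tau\le1$, are uniformly bounded in each norm $\|\cdot\|_{N-1,\lambda}$. By \eqref{Tc}, both displayed functions are bounded in that norm by $C_\lambda\cD^{1/2}$. Interior elliptic estimates, summed over unit cubes, finish the proof.
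\end{proof}

\section{Far Field Estimates}\label{S:F}

For $j\in\mathbb Z$ and $r>0$ define
\[
|f|_{j,r}=\sum_{n\ge0}\frac{r^n}{n!}\max_{|\nu|=n}\|\omega_{j,n}\partial^\nu f\|_\infty,\qquad
\omega_{j,n}=\begin{cases}\jy_R^{n-j},&n\le j,\\R^{-1}\jy_R^{n-j+1},&n>j.\end{cases}
\]
These norms allow growth like $|y|^j$, but require one extra power of decay of derivatives of order greater than $j$. The weights satisfy
\[
\omega_{i+j,l+n}\le\omega_{i,l}\omega_{j,n},\qquad\omega_{j-1,n}=\omega_{j,n+1},\qquad\omega_{j+1,n}\le R^{-1}\omega_{j,n}.
\]
By Leibniz's rule, scalar functions therefore obey
\begin{equation}\label{calc}
|fg|_{i+j,r}\le|f|_{i,r}|g|_{j,r},\qquad
|\partial_lf|_{j-1,r}\le\partial_r|f|_{j,r},\qquad
|f|_{j+1,r}\le R^{-1}|f|_{j,r}.
\end{equation}
Also $|y_l|_{1,r}\le1+r$. The extra decay ensures that
\begin{equation}\label{embed}
\|v\|_{\cW}\le C_{R,r}|v|_{1,r}.
\end{equation}
Set $r_0=1/(4C_*)$, $\varrho=r_0/(2M)$ and $r(s)=r_0-\varrho s\ge r_0/2$. Lemma \ref{L:split} and \eqref{Ta} give
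\begin{equation}\label{zsharp}
|\zeta^\sharp(s)|_{0,2r_0}\le C_RY(s).
\end{equation}

For given $v$ and $\theta^\sharp$, consider the following linear system with zero initial data:
\begin{equation}\label{far}
\begin{aligned}
(\partial_s+v\cdot\nabla)\sigma^\sharp-y\cdot w^\sharp+\dv w^\sharp&=0,\\
(\partial_s+v\cdot\nabla+\mathsf d+B)w^\sharp+\mu(1+\theta^\sharp)P\nabla\sigma^\sharp
&=-\mu P(\nabla\theta^\sharp-\theta^\sharp y)-\Gamma y.
\end{aligned}
\end{equation}
We use a decreasing radius of analyticity, as in the abstract Cauchy--Kovalevskaya theorem \cite{Ni}. Taking $R$ large makes the decrease slow enough to reach $s=S$.

\begin{proposition}\label{P:F}
There is $R=R(M,r_0)$ such that, if $|v(s)|_{1,r(s)}\le1/R$ and $\mu|\theta^\sharp(s)|_{0,2r_0}\le1$ for all $s$, then \eqref{far} has a solution on $[0,S)$ with
\[
|w^\sharp(s)|_{1,r(s)}+|\sigma^\sharp(s)|_{2,r(s)}\le C_R\int_0^s\big(\mu|\theta^\sharp|_{0,2r_0}+|\Gamma|\big).
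\]
It is unique in the Banach space defined in the proof.
\end{proposition}

\begin{proof}
For $U=(\sigma^\sharp,w^\sharp)$ put $|U|_r=R|\sigma^\sharp|_{2,r}+|w^\sharp|_{1,r}$. Write \eqref{far} as
\[
\partial_sU+(0,\mathsf dw^\sharp)=\mathcal GU+G_0.
\]
By \eqref{calc}, $R|\dv w^\sharp|_{2,r}\le CR^{-1}\partial_r|U|_r$ and $|\nabla\sigma^\sharp|_{1,r}\le CR^{-1}\partial_r|U|_r$. At $r=r(s)$ it follows that
\[
|\mathcal GU|_r\le C\Big(|v|_{1,r}+\frac{1+\mu|\theta^\sharp|_{0,r}}R\Big)\partial_r|U|_r+CR|U|_r,
\]
with $C$ independent of $R$. Choose $R\ge6C/\varrho$ and $K_0=2CR$. Then
\begin{equation}\label{half}
|\mathcal GU|_r\le\tfrac12(K_0|U|_r+\varrho\,\partial_r|U|_r).
\end{equation}
Since $\partial_r|\theta^\sharp|_{0,r}\le r_0^{-1}|\theta^\sharp|_{0,2r_0}$ for $r\le r_0$, we also have $|G_0|_r\lesssim\mu|\theta^\sharp|_{0,2r_0}+|\Gamma|$.

Suppose that $\partial_sU+(0,\mathsf dw^\sharp)=G$ and $U(0)=0$. Since $\mathsf d\ge0$, the coefficient of $r^n$ in $|U(s)|_r$ is at most the time integral $a_n(s)$ of the corresponding coefficient of $|G|_r$. Differentiate $e^{-K_0s}r(s)^na_n(s)$, integrate, and sum over $n$. With all norms evaluated at the current radius, this gives
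\[
e^{-K_0s}|U(s)|_r+\int_0^se^{-K_0s'}(K_0|U|_r+\varrho\,\partial_r|U|_r)\,ds'
\le\int_0^se^{-K_0s'}|G|_r\,ds'.
\]
Use the integral on the left, with $s=S$, as a Banach space norm. By \eqref{half}, the Duhamel map for \eqref{far} is a contraction in this space. The same inequality for general $s$ gives the stated bound.
\end{proof}

From now on $R$ is fixed, and constants may depend on it.

\section{High Order Energy Estimates}\label{S:E}

The exponentially decaying part of the flow will solve a system of the form
\begin{equation}\label{near}
D\varsigma+\Psi\cdot W+\dv W=F_1,\qquad
DW+(\mathsf d+B_1)W+\mu zP\nabla\varsigma=F_2,
\end{equation}
where $D=\partial_s+w\cdot\nabla$ and all coefficients are given.

\begin{proposition}\label{P:E}
Assume \eqref{H}. Suppose that, for some $g\ge1$ with $\int_0^Sg^2\lesssim1$ and all $|\nu|\le N$,
\begin{gather*}
\|w\|_{\cW}+z+z^{-1}+|\nabla z|+\varpi|\partial^\nu\Psi|+|\partial^\nu B_1|\lesssim1,\qquad z>0,\\
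\|\varpi\partial_sz\|_\infty+\|\nabla z\|_{H^{N-1}_{\uloc}}\lesssim g.
\end{gather*}
There is $\lambda_0$, depending only on these bounds, such that \eqref{near} has a unique solution satisfying
\[
\|(\sqrt\mu\,\varsigma,W)(s)\|_N\lesssim\|(\sqrt\mu\,\varsigma,W)(0)\|_{N,\lambda_0}
+\int_0^s\|(\sqrt\mu\,F_1,F_2)\|_{N,\lambda_0}
\]
whenever the right side is finite.
\end{proposition}

\begin{proof}
For a function $\lambda(s)\ge0$ to be chosen, let
\[
\mathfrak h=e^{2\lambda\jy}\sum_{|\nu|\le N}\big(\mu z|\partial^\nu\varsigma|^2+P^{-1}\partial^\nu W\cdot\partial^\nu W\big),\qquad\cH=\int\mathfrak h.
\]
Differentiate \eqref{near} and compute $\partial_s\cH$. The terms containing $\mathsf d$ and $\mu_s$ are nonpositive. The principal acoustic terms combine into
\[
-2\mu\int e^{2\lambda\jy}z\dv(\partial^\nu\varsigma\,\partial^\nu W),
\]
which is at most $C(1+\lambda)\cH$ after integration by parts.

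Differentiating the weight along the flow contributes at most $(2\lambda_s+C\lambda)\int\jy\mathfrak h$. The terms containing $Dz$ and $\partial^\nu(\Psi\cdot W)$ contribute at most $Cg\int\jy\mathfrak h$. These constants do not depend on $\lambda$. The terms with $P_s$, $\dv w$ and $B_1$ contribute $C\cH$.

Suppose that $\lambda\le\lambda_0$. The weight then varies by a bounded factor on each unit cube. By \eqref{comm}, the commutators with $w\cdot\nabla$ and $z\nabla$ contribute at most $C_{\lambda_0}g\cH$. Altogether,
\[
\partial_s\cH\le\big(2\lambda_s+C_1(\lambda+g)\big)\int\jy\mathfrak h
+C_{\lambda_0}g\cH+C\cH^{1/2}\|(\sqrt\mu\,F_1,F_2)\|_{N,\lambda_0},
\]
with $C_1$ independent of $\lambda_0$. Define $\lambda$ by
\[
2\lambda_s=-C_1(\lambda+g),\qquad\lambda(S)=0.
\]
Then $0\le\lambda\le\lambda_0$ for a constant $\lambda_0$ determined by $C_1$, $M$ and the bound for $\int g^2$. Gronwall's inequality proves the estimate.

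For existence, mollify the coefficients in $y$ and approximate the data and sources by smooth compactly supported functions. The system is symmetric hyperbolic, with characteristic speeds bounded by $C\jy$. The approximate solutions thus remain compactly supported, and the usual linear theory applies. The estimate lets us pass to the limit. Uniqueness follows from the local $L^2$ estimate, since domains of dependence are bounded.
\end{proof}

\section{Fixed Point Argument and Proof of the Main Theorems}\label{S:P}

\begin{proof}[Proof of Proposition \ref{P:main}]
Choose $M_1=M_1(N,M)$ with $\|V\|_{\cW}+1\le M_1$. This determines, in order, $\varepsilon_*$, $r_0$ and $R$. For a constant $K\ge1$ to be fixed below, put
\[
p(s)=2K\eta e^{2K^2s},\qquad q(s)=\eta+\Big(\int_0^sp^2\Big)^{1/2}.
\]
Then $Kq\le p$. All implicit constants below are independent of $K$. Once $K$ is fixed, we choose $\eta_0$ to make $p$ and $q$ as small as needed.

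Let $\mathcal K$ be the set of continuous triples $(v,\widehat W,\varphi)$ on $[0,S)\times\R^3$ such that
\[
|v(s)|_{1,r(s)}+\|\widehat W(s)\|_N\le p(s),\qquad\|\varphi(s)-1\|_{\cZ}\le\varepsilon_*.
\]
If $b=0$, we require $\varphi=1$. This set is convex and closed under locally uniform convergence. We define a map on it in three steps.

\textbf{Temperature.} Put $w=v+V+\widehat W$. By \eqref{embed}, $\|w-V\|_{\cW}\lesssim p$, so $\|w\|_{\cW}\le M_1$. Solve the continuity equation with this velocity. Then solve \eqref{lin1}--\eqref{lin2} with $\zeta_0=((1+\theta_0)^{b+1}-1)/(b+1)$. In \eqref{Ta} we have $Y\lesssim n_0+(\int_0^sp^2)^{1/2}$. The definition of $\eta$ gives
\begin{equation}\label{Ysmall}
Y\lesssim1,\qquad(\mu(0)+b)Y\lesssim q.
\end{equation}
Define
\[
f(\zeta)=(1+(b+1)\zeta)^{1/(b+1)}-1,\qquad
\theta=f(\zeta),\qquad\theta^\sharp=f(\zeta^\sharp),\qquad\theta^\flat=\theta-\theta^\sharp.
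\]
If $b=0$, then $f$ is the identity and $z=1+\theta\gtrsim1$ by Proposition \ref{P:T}. If $b>0$, then $Y$ is small by \eqref{Ysmall}, so $z$ is close to $1$. In that case we may expand $f(\zeta^\sharp)$ in the Banach algebra with norm $|\cdot|_{0,2r_0}$. We may also apply the Moser composition estimate on unit cubes to $f(\zeta^\sharp+\zeta^\flat)-f(\zeta^\sharp)$. In both cases, \eqref{zsharp} and Lemma \ref{L:split} yield
\begin{equation}\label{thetas}
\|\theta\|_{\cZ}+|\theta^\sharp|_{0,2r_0}\lesssim Y,\qquad
\|\theta^\flat\|_{N+1,\lambda}\le C_\lambda\cD^{1/2}.
\end{equation}
By \eqref{lin1} and \eqref{Tc},
\begin{equation}\label{dtheta}
\|\varpi\partial_s\theta\|_\infty\lesssim\cD^{1/2}+\|w\|_{\cW}.
\end{equation}
Also $\|z^b-1\|_{\cZ}\le CbY\le\varepsilon_*$ for small $\eta_0$.

\textbf{Analytic part.} By \eqref{Ysmall} and \eqref{thetas}, Proposition \ref{P:F} applies. The solution of \eqref{far} satisfies
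\begin{equation}\label{sharpbound}
|w^\sharp|_{1,r(s)}+|\sigma^\sharp|_{2,r(s)}\lesssim q(s).
\end{equation}

\textbf{Sobolev part.} Solve \eqref{near} with data $(\sigma_0,w_0-V(0))$ and
\begin{gather*}
\Psi=\nabla\sigma^\sharp-y,\qquad B_1=B+\nabla w^\sharp,\qquad F_1=-\Psi\cdot V-\dv V,\\
F_2=-(v+\widehat W)\cdot\nabla V-V\cdot\nabla w^\sharp-\mu P(\nabla\theta^\flat+\theta^\flat\Psi).
\end{gather*}
By \eqref{thetas}--\eqref{sharpbound}, Proposition \ref{P:E} applies with $g=1+\cD^{1/2}$. Use the compact support of $V$, and \eqref{thetas} with $\lambda=\lambda_0+1$, to obtain
\[
\sqrt\mu\,\|F_1\|_{N,\lambda_0}\lesssim\eta,\qquad
\|F_2\|_{N,\lambda_0}\lesssim p+q+\mu(0)\cD^{1/2}.
\]
The initial norm is at most $C\eta$. Hence \eqref{Ta} and \eqref{Ysmall} give
\begin{equation}\label{flatbound}
\|(\sqrt\mu\,\varsigma,W)(s)\|_N\lesssim q(s).
\end{equation}
Choose $K$ larger than the sum of the constants in \eqref{sharpbound} and \eqref{flatbound}, and then choose $\eta_0$. The map
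\[
(v,\widehat W,\varphi)\longmapsto(w^\sharp,W,z^b)
\]
now sends $\mathcal K$ into itself.

\textbf{The fixed point.} On compact subsets of $[0,S)\times\R^3$, the outputs and their spatial gradients are uniformly bounded. By the equations, their time derivatives are bounded in $L^2_sL^\infty_y$. The image is therefore relatively compact.

Suppose a sequence of inputs converges locally uniformly. By interpolation, the velocities converge together with their first spatial derivatives. The bounds above allow us to pass to the limit, along a subsequence, in each linear problem. The limits belong to the stated uniqueness classes, by lower semicontinuity. They are thus the outputs of the limiting input, and the map is continuous. The Schauder--Tychonoff theorem provides a fixed point.

At this point $w=w^\sharp+V+W$. Add \eqref{V}, \eqref{far} and \eqref{near}. The result is \eqref{S1}--\eqref{S2} with $\sigma=\sigma^\sharp+\varsigma$. Uniqueness for the continuity equation shows that $e^{\sigma-|y|^2/2}$ is the density used in the first step. Since $\varphi=z^b$, \eqref{lin1}--\eqref{lin2} give \eqref{S3} and $\int L\zeta=0$.

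Locally, $\sigma$ and $w$ are bounded in $H^N$. The function $Q$ is bounded in $H^{N-2}$ and continuous in $L^2$, and $\zeta$ is bounded in $H^N$ by ellipticity. Interpolation and the equations show that the solution is classical. The bounds for $m$ and $\nabla\sigma$ come from Lemma \ref{L:m}. The bound for $\jy^{-2}\sigma$ follows by integrating \eqref{S1} along the flow. Finally, \eqref{Poinc}, \eqref{Tb}, \eqref{thetas} and \eqref{dtheta} give the rest of \eqref{mainbound}.
\end{proof}

In the original variables these solutions are regular, and hence unique by Appendix \ref{A:unique}.

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemma \ref{L:A} the Dyson solution defines a frame. Apply Proposition \ref{P:main} with $V=0$ and $\Gamma=0$. Then $n_0+\eta\lesssim\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $A=A_0+tA_1$ and $\overline T=\varepsilon(\det A_0)^{1/\alpha}$. The matrices $(1-\tau)\mathrm{Id}+\tau\nabla u_0(x)$, $0\le\tau\le1$, form a compact set of invertible matrices. In particular \eqref{frame} holds. Since $b=0$, \eqref{H} holds with $M$ independent of $\varepsilon\le1$.

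The field $\pi(y)=u_0(A_0y)-A_1y$ is smooth and compactly supported. In the frame, free particles follow
\[
X_0(t,y)=y+tA^{-1}\pi(y),\qquad
\nabla X_0=A^{-1}\big(\mathrm{Id}+t\nabla u_0(A_0y)\big)A_0.
\]
These maps equal the identity outside a fixed ball. Their derivatives of each positive order and their inverse Jacobian matrices are uniformly bounded. They are proper local diffeomorphisms of $\R^3$, and hence diffeomorphisms. Moreover,
\[
\partial_tX_0=A^{-1}A_0A^{-1}\pi,\qquad h\ge(1+t)^{-2}.
\]
Thus $V=h^{-1}(\partial_tX_0)\circ X_0^{-1}$ is bounded in $H^{N+1}$ and has fixed compact support. It solves \eqref{V}, which expresses zero acceleration because $A''=0$, and $V(0)=w_0$.

The functions $\sigma_0,\theta_0$ are compactly supported and independent of $\varepsilon$, and $\Gamma=-\mu P$ satisfies $|\Gamma|\lesssim\varepsilon$. After enlarging $M$, Proposition \ref{P:main} applies with $\eta\lesssim\sqrt\varepsilon$. Its hypotheses persist under small changes of the data in $\cX$.
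\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
(i) We have $|\partial_sm|+|\nabla m|\lesssim\jy^2e^{-c|y|^2}$. Thus $m$ converges in $L^1\cap L^\infty$ as $s\to S$. By \eqref{frame}, $O$ converges to an invertible matrix. With $y=O^{-1}\xi$,
\[
(1+t)^3\rho(t,(1+t)\xi)=\frac{m(s,y)}{\det O},\qquad
u(t,(1+t)\xi)-\xi=(1+t)(O'y+hOw).
\]
Both claims follow, since $|O'|\lesssim h$ and $(1+t)h\to0$.

(ii) By \eqref{mainbound} and $z\gtrsim1$, we have $\sup T/\inf T-1\lesssim1/k$. Formula \eqref{k} gives the stated rates. The zero flux condition implies $\partial_s\int mz=-\int maz$, which is bounded. Therefore $\bar z$ converges as $s\to S$, and $z$ converges uniformly to the same positive constant. It remains to note that $(1+t)^\beta T=\overline T(\det O)^{-1/\alpha}z$.

(iii) Here $k$ is constant. Hence \eqref{H} holds on every interval $[s_0,S)$, after translation, with the same $M$. Proposition \ref{P:main} applies to small data at time $s_0$ with uniform constants.

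Fix a nonzero $\chi\in C_c^\infty$ with $\int\chi=0$. Consider the small data whose norm $\varepsilon$ in $\cX$ satisfies $|\int\chi\theta(s_0)|>c_\chi\varepsilon$. For a sufficiently small fixed $c_\chi>0$, they form an open set containing arbitrarily small elements. By \eqref{mainbound},
\[
\|\chi\|_{L^1}\osc\theta(s)\ge\Big|\int\chi\theta(s)\Big|
\ge\big(c_\chi-C(S-s_0)^{1/2}\big)\varepsilon.
\]
If $t_0$ is large, the right side is at least $c_\chi\varepsilon/2$. Since $z$ is bounded, this proves the claim.
\end{proof}

\appendix

\section{Time Based Inequalities}\label{A:time}

We verify \eqref{H} for a fixed frame. In all three cases of \eqref{h}, the function $h$ is integrable, $h(0)=1$ and
\[
-\frac{h'}h\le\frac{1+\delta}{1+t}.
\]
In the third case this inequality is \eqref{brange}. It implies $\mathsf d\ge0$ because $\delta\le1$, and $\mu_s\le0$ because $2\delta\le\beta$. It also gives $h\ge(1+t)^{-1-\delta}$. By \eqref{frame}, $\partial_sO=O'/h$ is then bounded, which proves the bounds for $B$, $P$ and $\Lambda$. Finally,
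\begin{equation}\label{k}
k=\kappa\overline T^{\,b}\cdot\begin{cases}
(1+t)^{2+\delta-\beta b},&\beta b<2,\\
\big(1+\frac\delta2\log(1+t)\big)^2,&\beta b=2,\\
1,&\beta b>2.
\end{cases}
\end{equation}
Thus $k\ge k(0)>0$. The quotient $k_s/k$ is a constant multiple of $k^{\delta/(2+\delta-\beta b)}$ in the first case and of $k^{1/2}$ in the second. It vanishes in the third. Both exponents are less than $1$, so \eqref{H} holds for large $M$.

\section{Uniqueness}\label{A:unique}

\begin{lemma}
Two regular solutions with the same initial data coincide.
\end{lemma}

\begin{proof}
Use a common frame on a compact interval $[0,s_1]\subset[0,S)$, and allow constants to depend on both solutions and on $s_1$. Write $[f]=f_1-f_2$, $D=\partial_s+w_1\cdot\nabla$ and $n_i=m_iz_i^{-b}$. Choose $\omega=e^{-c|y|^2}$ with $m_1+m_2\lesssim\omega$. Choose $g\ge1$ in $L^2_s$ with $|\partial_sz_i|\le g\jy$.

Equation \eqref{S3} reads
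\[
n_i(\partial_s\zeta_i+w_i\cdot\nabla\zeta_i+a_iz_i^{b+1})=kL\zeta_i,
\]
and the expression in parentheses is bounded by $Cg\jy$. Also $|[n]|\lesssim n_1|[\zeta]|+\omega|[\sigma]|$. Subtracting the equations gives
\begin{align*}
|D[\sigma]+\dv[w]|&\lesssim\jy|[w]|,\\
|D[w]+\mu z_1P\nabla[\sigma]|&\lesssim|[w]|+\jy|[\zeta]|+|\nabla[\zeta]|,\\
\big|n_1(D[\zeta]+\alpha^{-1}z_2^{b+1}\dv[w])-kL[\zeta]\big|
&\lesssim n_1|[w]|+g\jy\big(n_1|[\zeta]|+\omega|[\sigma]|\big).
\end{align*}
Set
\[
\mathfrak e=\omega\big(\mu z_1[\sigma]^2+P^{-1}[w]\cdot[w]\big)+n_1[\zeta]^2,\qquad E=\int\mathfrak e.
\]
The function $L[\zeta]$ has Gaussian decay and zero integral, while $[\zeta]\in\cV$. Hence
$\int[\zeta]L[\zeta]=-\int\Lambda\nabla[\zeta]\cdot\nabla[\zeta]$.
By \eqref{Poinc},
\[
\|\jy\omega^{1/2}[\zeta]\|\lesssim E^{1/2}+\|\nabla[\zeta]\|.
\]
In computing $\partial_sE$, integrate by parts in the acoustic terms and in the term containing $[\zeta]\dv[w]$. The spatial logarithmic derivatives of the weights are bounded by $C\jy$, and $|D\omega|\lesssim\jy^2\omega$. Absorbing the terms with $\nabla[\zeta]$ into the dissipation, we obtain
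\[
\partial_sE\lesssim g^2\int\jy^2\mathfrak e.
\]

We conclude by an argument of Yudovich's type \cite{Yu}. Since $\mathfrak e\lesssim\jy^4e^{-c|y|^2}$, splitting the integral at $|y|=\ell\ge1$ gives
\[
\partial_sE\le Cg^2(\ell^2E+e^{-c\ell^2/2}),\qquad
E(s)\le\exp\Big(\ell^2\Big(C\int_0^sg^2-\frac c2\Big)\Big).
\]
Letting $\ell\to\infty$ shows that $E=0$ as long as $C\int_0^sg^2<c/2$. Finitely many repetitions cover $[0,s_1]$.
\end{proof}

\end{document}
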